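\documentclass[a4paper,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\la}{\longrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Qgh}{\mathcal{Q}_{g,h}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Can}{C^{\an}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\lab}{\operatorname{lab}}
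\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\SP}{\operatorname{Sp}}

\begin{document}

\title[Moduli of quotients of Jacobians]
{On the number of moduli of quotients of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of moduli of a family of $g$-dimensional complex
abelian varieties which are quotients of Jacobians of genus $h$.
If the family is Hodge generic, we prove that this number is less than
$g(2\log_2h+4)$; the classical count of parameters gives $3h-3$.
The same bound holds for generic families with multiplication by a
totally real or an imaginary quadratic field.
As applications, we bound the number of moduli of Prym--Tyurin
varieties logarithmically in the exponent, and that of Albanese
varieties of surfaces of general type logarithmically in $K^2$.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

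Let $A$ be a complex abelian variety of dimension $g$. A smooth
linear curve section $C\subset A$ induces a surjection
$$
J(C)\la A,
$$
so every abelian variety is a quotient of a Jacobian. The moduli
space $\Ag$ of principally polarized abelian varieties is thereby
filtered by the loci
$$
\Qgh:=\{A\in\Ag:\ A\text{ is a quotient of a Jacobian of genus at
most }h\}.
$$

The first steps of this filtration contain familiar families: the
Jacobians, with $3g-3$ moduli, appear for $h=g$, and the Prym
varieties, with $3g$ moduli if $g\geq 5$, for $h=2g+1$. At the other
end, linear sections show that $\Qgh=\Ag$ once $\log h$ is of the
order of $g\log g$.

How fast does $\Qgh$ grow in between?
A Jacobian has only countably many quotients, so a subvariety of
$\Qgh$ has dimension at most $3h-3$. This gives no information when
$h$ exceeds about $g^2/6$. We show here that the growth is at most
logarithmic in $h$: every Hodge generic subvariety $S$ of $\Ag$
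contained in $\Qgh$ satisfies
\begin{equation}
\label{mainbound}
\dim S<g\,(2\log_2h+4);
\end{equation}
see Theorem~\ref{main}. Here ``Hodge generic'' means that $S$ lies in
no proper special subvariety of $\Ag$, as is the case if the
monodromy of $S$ is Zariski dense in $\SP_{2g}$.

Thus, as long as $h$ is bounded by a fixed power of $g$, no such
family has more than $O(g\log g)$ moduli. In this range the bound is
optimal up to the factor $\log g$, because of the Jacobians
themselves (Remark~\ref{sharp}). It applies to Prym--Tyurin varieties,
and to Albanese varieties of projective varieties of given degree
(Corollary~\ref{appl}).

A direct approach by degeneration meets an obstacle: we have no
control on how $S$ approaches the boundary of $\Ag$. So we use only
interior points of $S$. By means of the Ax--Schanuel theorem we show
that, if $\dim S\geq mg$, then {\it every} abelian variety of
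dimension $m$ is an isogeny factor of some member of $S$
(Proposition~\ref{factor}). It is then enough to exhibit a single
abelian variety of dimension $m$ all of whose curves have genus
exponential in $m$.

We construct one in Theorem~\ref{example}, as the top of a tower of
degenerations, each of toric rank one. Under such a degeneration a
point acquires a {\it position} on a circle and a {\it label} in the
abelian part. On the reduction of a curve, the position is constant
along each component which is not contracted in the abelian part, and
the label is constant along each connected piece which is. Now take
many points of the curve, with distinct positions and distinct labels.
Either there are many uncontracted components, or most of the points
lie on contracted pieces; and each such piece leaves two marked points
on the uncontracted components (Proposition~\ref{doubling}). Going
down the tower, components and marked points multiply, and the genus
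bounds the number of both.

If $S$ is not Hodge generic, it has to be studied inside the smallest
special subvariety containing it. We do this at the end of the paper
for real and for imaginary quadratic multiplication, and obtain the
same bound (Theorem~\ref{endo}).

\

Curves on a very general member of the whole of $\Ag$ were studied in
\cite{BCV} and by Pirola in \cite{P95}, where their genus is shown to
grow at least quadratically with $g$. Linear bounds for their gonality
are given in \cite{Mart}, improving on \cite{V}. An exponential bound
for their degree was recently found by Engel and Schreieder
\cite{ES}; the question of an exponential bound for their genus comes
up in \cite{A}. Such a bound is the special case $S=\Ag$ of
Corollary~\ref{verygen}, which deals with families of any dimension.
For Prym--Tyurin varieties of exponent $e$, the case $e=2$ is treated
in \cite{W}, and in general Debarre's genus bound, \cite{D},
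Thm.~5.1, gives $O(e^2g)$ moduli. We get $O(g\log(eg))$.

Both of our tools have a history. Degenerations of toric rank one, and
their extension classes, were used to study curves on Jacobians in
\cite{BP} and \cite{Marc}. Specializing to abelian varieties isogenous
to products is the method of \cite{P89} and \cite{V}, and density
criteria for such points go back to \cite{CP}. The proof of
Proposition~\ref{factor} is the ``likely intersections'' argument of
\cite{EtS} and \cite{KU}; an argument of the same kind is used in
\cite{GMST} to bound the dimension of compact subvarieties of $\Ag$.

Two questions are left open. We do not know whether the factor
$\log g$ is needed when $h$ is polynomial in $g$. And our method says
nothing about families lying in a compact Shimura variety.

Section~\ref{rankone} collects what we need on abelian varieties of
toric rank one. In Section~\ref{reduction} we analyze the reduction of
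a curve mapping to one of them, and in Section~\ref{tower} we iterate
this analysis. Section~\ref{families} contains the proof of
\eqref{mainbound} and its applications; the case of extra
endomorphisms starts at \ref{pel}.

\section{Abelian varieties of toric rank one}
\label{rankone}

\begin{nota}
\label{setup}
{\it Setup.}
All fields have characteristic zero. A {\it curve} is a smooth,
connected, projective curve over an algebraically closed field, and
$g(C)$ denotes the genus of the curve $C$.

Let $A$ be a nonzero abelian variety over an algebraically closed
field. A {\it curve in $A$} is a nonconstant morphism $f:C\to A$ from
a curve. We let $\gamma(A)$ be the least genus of a curve in $A$. If
$A$ is a quotient of $J(C)$, then $\gamma(A)\leq g(C)$.

The number $\gamma(A)$ does not change when the ground field is
replaced by a larger algebraically closed field. Indeed, a curve in
$A$ over the larger field spreads out over a finitely generated
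algebra over the smaller one, and can be specialized at a general
closed point.
\end{nota}

\begin{nota}
\label{valued}
{\it The valued field.}
In this section and the next, $k$ is an algebraically closed field,
and $K:=k((t^{\R}))$ is the field of Hahn series with real exponents.
It is algebraically closed and complete, with residue field $k$ and
value group $\R$. We normalize the absolute value so that
$-\log|t|=1$. Analytic spaces are those of Berkovich \cite{Be}. For a
variety $X$ over $k$ or $K$, we write $X^{\an}$ for the
analytification of $X_K$.

Let $B$ be an abelian variety over $k$. A point $x\in B^{\an}$ gives a
point of $B$ with values in the completed residue field
$\mathcal H(x)$. By properness, it reduces to a point with values in
the residue field of $\mathcal H(x)$.

Let $b\in B(k)$. Choose an affine neighborhood $U$ of $b$, and
generators $u_1,\dots,u_N$ of the $k$-algebra $\mathcal O(U)$ which
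vanish at $b$. The set of points reducing to $b$ is
\begin{equation}
\label{tube}
\{x\in U^{\an}:\ |u_i(x)|<1\text{ for }i=1,\dots,N\}.
\end{equation}
In particular, it is open.
\end{nota}

\begin{nota}
\label{unif}
{\it Uniformization.}
Let $B$ be a simple, principally polarized abelian variety over $k$,
and let $y\in B(k)$ be a point of infinite order. The polarization
attaches to $y$ a line bundle $L_y\in\Pic^0B$ of infinite order. The
complement $G$ of its zero section is an extension of algebraic groups
over $k$,
$$
0\la\Gm\la G\la B\la 0.
$$
We write the group law of $G$ additively.

If $G$ is trivial over the affine open set $U\subset B$, with fiber
coordinate $z$, put
$$
\val(x):=-\log|z(x)|
$$
for each $x\in G^{\an}$ whose image in $B^{\an}$ reduces into $U$.
The transition functions are units defined over $k$, so these formulas
define a continuous function $\val:G^{\an}\to\R$. It satisfies
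$\val(x+a)=\val(x)+\val(a)$ for $a\in G(K)$.

We use the following case of the construction of Mumford and Raynaud;
see \cite{FC}, Ch.~III, and \cite{BL}. After replacing $z$ by $z^{-1}$
if necessary, there is a point $\lambda\in G(k((t)))$ lying over $y$,
with $\val(\lambda)=1$, such that
$$
G^{\an}/\Z\lambda=A^{\an}
$$
for a principally polarized abelian variety $A$ over $K$, of dimension
$\dim B+1$. (The symmetry condition on the periods is automatic in
rank one, and the choice of sign is the positivity condition.) The map
$G^{\an}\to A^{\an}$ is a topological covering and a local
isomorphism. Moreover, $A$ is defined over $k((t))$ and has
semiabelian reduction $G$. We write $A=A(B,y)$.
\end{nota}

\begin{defi}
\label{poslab}
Let $A=A(B,y)$ and $a\in A(K)$. Choose a lift $\tilde a\in G(K)$. The
{\it position} of $a$ is the class of $\val(\tilde a)$ modulo $\Z$.
The {\it label} of $a$ is the class modulo $\Z y$ of the reduction of
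the image of $\tilde a$ in $B(K)$. Neither depends on the lift, so we
get homomorphisms
$$
\pos:A(K)\la\R/\Z
\qquad\text{and}\qquad
\lab:A(K)\la B(k)/\Z y.
$$
\end{defi}

\begin{lemma}
\label{nolift}
In the situation of \ref{unif}, the following statements hold.
\begin{enumerate}[{\rm (i)}]
\item\label{nolift1} For each curve $C$ over $K$, every analytic map
$\Can\to G^{\an}$ is constant.
\item\label{nolift2} The abelian variety $A(B,y)$ is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
By GAGA, an analytic map $\Can\to G^{\an}$ consists of a morphism
$\phi:C\to B_K$ and a trivialization of $\phi^*L_y$. Suppose $\phi$ is
not constant. Since $B$ is simple, $\phi^*:\Pic^0B_K\to\Pic^0C$ has
finite kernel. But this kernel contains $L_y$, which has infinite
order. So $\phi$ is constant. The map is then given by a unit on $C$,
and is constant as well. This proves (\ref{nolift1}).

Suppose $A(B,y)$ is isogenous to a product of two nonzero abelian
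varieties. Their toric ranks add up to $1$, so one of them has good
reduction. An isogeny induces an isogeny of semiabelian reductions.
Hence $G$ contains a nonzero abelian variety, contradicting
(\ref{nolift1}).
\end{proof}

\section{Reduction of curves with marked points}
\label{reduction}

We keep the notation of \ref{unif}, and set $A:=A(B,y)$. The following
proposition is the inductive step of our construction.

\begin{prop}
\label{doubling}
Let $H\subset A(K)$ be a subgroup on which both $\pos$ and $\lab$ are
injective, and let $H'\subset B(k)$ be the inverse image of $\lab(H)$.
Let $f:C\to A$ be a curve in $A$, of genus $h$, whose image contains
$T\geq 1$ distinct points of a coset of $H$. Then
\begin{equation}
\label{crude}
T\leq 2h-1.
\end{equation}
Furthermore, there are an integer $m\geq 1$, curves $f_i:C_i\to B$ in
$B$ and integers $T_i\geq 1$, for $i=1,\dots,m$, with the following
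properties.
\begin{enumerate}[{\rm (i)}]
\item\label{d1} The image of $f_i$ contains $T_i$ distinct points of a
coset of $H'$.
\item\label{d2} $g(C_1)+\cdots+g(C_m)\leq h$.
\item\label{d3} $(T_1+1)+\cdots+(T_m+1)\geq 2T$.
\item\label{d4} If $m=1$, then $T_1\geq 2$.
\end{enumerate}
\end{prop}

Before proving it we describe how $f$ cuts $\Can$ into pieces.

\begin{nota}
\label{berk}
{\it Analytic curves.}
We need the following standard facts about a curve $C$ of genus $h$
over $K$; see \cite{Be}, Ch.~4, \cite{BPR} and \cite{T}.
\begin{enumerate}[{\bf (A)}]
\item\label{bA}
If $x\in\Can$ is of type 2, the residue field of $\mathcal H(x)$ is
the function field of a curve $C_x$ over $k$. At every other point
this residue field is $k$.
\item\label{bB}
The tangent directions at a point $x$ of type 2 correspond to the
points $\xi\in C_x(k)$. If $u$ is analytic near $x$ and $|u(x)|=1$,
then the outgoing slope of $-\log|u|$ in the direction $\xi$ is the
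order at $\xi$ of the reduction of $u$.
\item\label{bC}
Each finite set of points of type 2 lies in a skeleton
$\Gamma\subset\Can$. This is a finite connected graph, and a
deformation retract of $\Can$. Its complement is a disjoint union of
open discs, each with a single boundary point. We have
\begin{equation}
\label{genusformula}
h=b_1(\Gamma)+\sum_{x\text{ of type }2}g(C_x).
\end{equation}
\item\label{bD}
If $z$ is an invertible analytic function on a connected open subset
of $\Can$, then $\log|z|$ is harmonic. Hence it is constant if it
attains a maximum or a minimum.
\end{enumerate}
\end{nota}

\begin{nota}
\label{regions}
{\it Essential points and regions.}
Let $f:C\to A$ be a curve in $A$. Form the fibered product
$$
\tC:=\Can\times_{A^{\an}}G^{\an}.
$$
It is a covering of $\Can$ with group $\Z$, not necessarily connected,
and it carries an equivariant analytic map $\tilde f:\tC\to G^{\an}$.
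We write $x+n$ for the translate of $x\in\tC$ by $n\in\Z$. Set
$\nu:=\val\circ\tilde f$. Then $\nu(x+n)=\nu(x)+n$.

Compose $\tilde f$ with $G^{\an}\to B^{\an}$ and reduce, as in
\ref{valued}. At a point $x\in\tC$ of type 2 this gives a morphism
$f_x:C_x\to B$. Since $\lambda$ lies over $y$, we have
\begin{equation}
\label{shift}
f_{x+n}=f_x+ny
\end{equation}
under the identification $C_{x+n}=C_x$.

We call $x$ {\it essential} if it is of type 2 and $f_x$ is not
constant. Let $\tV\subset\tC$ be the set of essential points, and let
$V:=\tV/\Z\subset\Can$. If $x$ is essential, then $g(C_x)\geq 1$. So
$V$ is finite by \eqref{genusformula}, and $\tV$ is closed and
discrete. By \ref{berk}~(\ref{bA}), every point $x$ which is not
essential reduces to a point $\beta(x)\in B(k)$, and
$\beta(x+n)=\beta(x)+ny$.

A {\it region} is a connected component $\Omega$ of
$\tC\smallsetminus\tV$. It is open, and its boundary $\partial\Omega$
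in $\tC$ consists of essential points. We fix a skeleton $\Gamma$
containing $V$.
\end{nota}

\begin{lemma}
\label{regionlemma}
Let $\Omega$ be a region.
\begin{enumerate}[{\rm (i)}]
\item\label{r1} The function $\beta$ takes a single value $b_\Omega$
on $\Omega$.
\item\label{r2} The region $\Omega$ maps isomorphically onto a
connected component of $\Can\smallsetminus V$, and its closure in
$\tC$ is compact.
\item\label{r3} If $x\in\partial\Omega$, then $b_\Omega\in f_x(C_x)$.
\item\label{r4} If $\partial\Omega$ is a single point $x$, then
$\nu=\nu(x)$ on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets \eqref{tube} are open, so $\beta$ is locally constant. This
gives (\ref{r1}).

Since $b_{\Omega+n}=b_\Omega+ny$ and $y$ has infinite order, the
stabilizer of $\Omega$ in $\Z$ is trivial. So $\Omega$ maps
isomorphically onto a component of $\Can\smallsetminus V$. Such a
component is either an open disc attached to a point of $V$, or the
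inverse image of a component of $\Gamma\smallsetminus V$ under the
retraction. Now, $\tC$ retracts properly onto the inverse image
$\widetilde\Gamma$ of $\Gamma$. In both cases the image of $\Omega$
lies in a finite subgraph of $\widetilde\Gamma$. This gives
(\ref{r2}).

Let $x\in\partial\Omega$, and let $\xi\in C_x(k)$ be a direction at
$x$ which points into $\Omega$. Put $b:=f_x(\xi)$, and choose $U$ and
$u_1,\dots,u_N$ as in \ref{valued}. The pullback of $u_i$ is analytic
near $x$, has absolute value at most $1$ at $x$, and reduces to
$u_i\circ f_x$, which vanishes at $\xi$. Hence it has absolute value
less than $1$ on a short open segment leaving $x$ in the direction
$\xi$. This follows from \ref{berk}~(\ref{bB}) if $u_i\circ f_x\neq 0$,
and from continuity otherwise. By \eqref{tube}, we have $\beta=b$ on
this segment. So $b_\Omega=b$, proving (\ref{r3}).

Finally, $G$ is trivial over a neighborhood of $b_\Omega$. So
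$\nu=-\log|z|$ on $\Omega$, for an invertible analytic function $z$.
Suppose $\partial\Omega=\{x\}$. If $\nu$ were not constant on the
compact set $\Omega\cup\{x\}$, it would attain its maximum or its
minimum on $\Omega$, against \ref{berk}~(\ref{bD}). This proves
(\ref{r4}).
\end{proof}

\begin{lemma}
\label{twoends}
Some region has at least two boundary points, and every region has at
least one.
\end{lemma}

\begin{proof}
Suppose that no region has two boundary points. Let $C'$ be a
connected component of $\tC$. Then $C'$ contains at most one essential
point. Indeed, an arc joining two of them would contain a subarc with
distinct essential endpoints and with interior in a region.

We claim that the stabilizer of $C'$ in $\Z$ is trivial. If $C'$
contains an essential point, the stabilizer fixes it, and $\Z$ acts
freely. If it contains none, then $C'$ is a region, and we apply
Lemma~\ref{regionlemma}~(\ref{r2}). So $C'\cong\Can$, and $f$ lifts to
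an analytic map $\Can\to G^{\an}$. As $f$ is not constant, this
contradicts Lemma~\ref{nolift}~(\ref{nolift1}).

In particular $V$ is not empty. Each component of $\tC$ maps onto
$\Can$, hence contains an essential point. Thus no region has empty
boundary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{doubling}]
Let $x_1,\dots,x_m\in\tV$ be representatives for the points of $V$. By
Lemma~\ref{twoends} we have $m\geq 1$. Put $C_i:=C_{x_i}$ and
$f_i:=f_{x_i}$. Then (\ref{d2}) follows from \eqref{genusformula}.

Choose $K$-points $p_1,\dots,p_T$ of $\tC$ lying over the given points
of $f(C)$. Let $\Omega_j$ be the region containing $p_j$, and put
$b_j:=b_{\Omega_j}$. By the hypothesis on $H$:
\begin{enumerate}[(a)]
\item\label{ha} the numbers $\nu(p_1),\dots,\nu(p_T)$ are distinct
modulo $\Z$;
\item\label{hb} the points $b_1,\dots,b_T$ are distinct modulo $\Z y$,
and all lie in $b_1+H'$.
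\end{enumerate}

If $\Omega_j$ has just one boundary point, then $\nu(p_j)$ is
congruent modulo $\Z$ to one of $\nu(x_1),\dots,\nu(x_m)$, by
Lemma~\ref{regionlemma}~(\ref{r4}). By (\ref{ha}), this happens for at
most $m$ values of $j$. Using Lemma~\ref{twoends}, we conclude that at
least $T-m$ of the $\Omega_j$ have two or more boundary points, and
that
\begin{equation}
\label{count}
\sum_{j=1}^T\#\partial\Omega_j\geq 2T-m.
\end{equation}

Each point of $\partial\Omega_j$ is of the form $x_i+n$ for a unique
$i$ and a unique $n\in\Z$. Attach to it the pair
$$
(i,\ b_j-ny).
$$
By Lemma~\ref{regionlemma}~(\ref{r3}) and \eqref{shift}, the point
$b_j-ny$ lies on $f_i(C_i)$. It also lies in $b_1+H'$, because
$y\in H'$. The pair determines $j$, by (\ref{hb}), and then it
determines $n$, because $y$ has infinite order. So, by \eqref{count},
we obtain at least $2T-m$ distinct pairs.

Let $T_i$ be the number of these pairs with first entry $i$. Then
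(\ref{d1}) and (\ref{d3}) hold. If $T_i=0$ we replace it by $1$, which
does no harm to either property. Suppose now that $m=1$. By
Lemma~\ref{twoends}, some region $\Omega$ has boundary points $x_1+n$
and $x_1+n'$ with $n\neq n'$. Then $b_\Omega-ny$ and $b_\Omega-n'y$
are distinct points of $f_1(C_1)$ in the same coset of $H'$. So we may
replace $T_1$ by $\max(T_1,2)$, and (\ref{d4}) holds too.

It remains to prove \eqref{crude}. Let $N$ be the number of components
of $\Gamma\smallsetminus V$ having at least two ends. By (\ref{hb}),
the $\Omega_j$ have distinct images in $\Can$. If $\Omega_j$ has two
boundary points, then its image is not a disc, and retracts onto one
of these $N$ components. Hence $N\geq T-m$.

A component of $\Gamma\smallsetminus V$ with $e$ ends has Euler
characteristic with compact supports at most $1-e$, and $e\geq 1$. So
$1-b_1(\Gamma)\leq m-N$. By \eqref{genusformula},
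$$
h\geq m+b_1(\Gamma)\geq N+1.
$$
Since also $h\geq m$, we get $T\leq N+m\leq 2h-1$.
\end{proof}

\section{Iterating the degeneration}
\label{tower}

\begin{thm}
\label{example}
For each $n\geq 1$ there exists a principally polarized complex
abelian variety $B_n$ of dimension $n$ such that
$$
\gamma(B_n)\geq\tfrac38\cdot 2^{n/2}.
$$
\end{thm}

\begin{proof}
For $n=1$ any elliptic curve will do, so let $n\geq 2$.

For $j=0,\dots,n-1$ we construct an algebraically closed field $k_j$,
a simple principally polarized abelian variety $A_j$ of dimension
$j+1$ over $k_j$, and a free subgroup $H_j\subset A_j(k_j)$ of rank
$n-1-j$.

To start, let $k_0:=\C$, let $A_0$ be an elliptic curve, and let $H_0$
be any free subgroup of rank $n-1$. Suppose that $1\leq j\leq n-1$,
and that $k_{j-1}$, $A_{j-1}$ and $H_{j-1}$ are given. Choose a basis
$y,z_1,\dots,z_s$ of $H_{j-1}$, where $s=n-1-j$. Put
$$
k_j:=k_{j-1}((t^{\R}))
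\qquad\text{and}\qquad
A_j:=A(A_{j-1},y).
$$
Then $A_j$ is simple by Lemma~\ref{nolift}~(\ref{nolift2}).

Next, choose real numbers $\theta_1,\dots,\theta_s$ such that
$1,\theta_1,\dots,\theta_s$ are linearly independent over $\Q$. With
$G$ as in \ref{unif}, lift $z_i$ to a point of $G(k_{j-1})$, and
translate the lift by $t^{\theta_i}\in\Gm(k_j)$. Let $a_i$ be the
image of the result in $A_j(k_j)$. It has position $\theta_i$ and
label $z_i$. Let $H_j$ be the group generated by $a_1,\dots,a_s$. Both
$\pos$ and $\lab$ are injective on $H_j$, which is free of rank $s$,
and the inverse image of $\lab(H_j)$ is $H_{j-1}$. So
Proposition~\ref{doubling} applies, with $H=H_j$ and $H'=H_{j-1}$.

Define an increasing function $w$ on the positive integers by
\begin{equation}
\label{weight}
w(1):=1,\qquad w(2):=\sqrt2,\qquad
w(T):=\tfrac23T\ \text{ for }T\geq 3.
\end{equation}
We claim that, for $1\leq j\leq n-1$, if a curve of genus $h$ in $A_j$
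passes through $T\geq 1$ distinct points of a coset of $H_j$, then
\begin{equation}
\label{claim}
h\geq\tfrac34\cdot 2^{(j-1)/2}\,w(T).
\end{equation}

For $j=1$, we have $h\geq(T+1)/2\geq\frac34w(T)$ by \eqref{crude}. For
$j\geq 2$, let $C_i$ and $T_i$ be given by
Proposition~\ref{doubling}. By induction, and by Lemma~\ref{numerical}
below,
$$
h\geq\sum_{i=1}^mg(C_i)
\geq\tfrac34\cdot 2^{(j-2)/2}\sum_{i=1}^mw(T_i)
\geq\tfrac34\cdot 2^{(j-1)/2}\,w(T).
$$
The claim is proved.

Taking $j=n-1$ and $T=1$ in \eqref{claim}, we get
$\gamma(A_{n-1})\geq\frac38\cdot 2^{n/2}$. Finally, $A_{n-1}$ and its
polarization are defined over the algebraic closure of a finitely
generated field. Embed this algebraic closure in $\C$, and let $B_n$
be the resulting complex abelian variety. By \ref{setup}, we have
$\gamma(B_n)=\gamma(A_{n-1})$.
\end{proof}

\begin{lemma}
\label{numerical}
Let $T,T_1,\dots,T_m$ be positive integers satisfying
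{\rm(\ref{d3})} and {\rm(\ref{d4})} of Proposition~\ref{doubling}, and
let $w$ be as in \eqref{weight}. Then
$$
w(T_1)+\cdots+w(T_m)\geq\sqrt2\,w(T).
$$
\end{lemma}

\begin{proof}
We have $w(a)\geq\frac{\sqrt2}{3}(a+1)$ for all $a\geq 1$. This is
clear for $a=1,2$, and for $a\geq 3$ it follows from
$2a/(a+1)\geq 3/2$. So, if $T\geq 3$,
$$
\sum_iw(T_i)\geq\tfrac{\sqrt2}{3}\sum_i(T_i+1)
\geq\tfrac{\sqrt2}{3}\cdot 2T=\sqrt2\,w(T).
$$
Suppose $T\leq 2$. Then $\sqrt2\,w(T)=w(T+1)\leq 2$, which settles the
case $m\geq 2$. If $m=1$, then $T_1\geq\max(2,2T-1)=T+1$, and we
conclude because $w$ is increasing.
\end{proof}

\section{Families of quotients of Jacobians}
\label{families}

From now on we work over $\C$. A {\it subvariety} is an irreducible,
locally closed algebraic subset.

\begin{nota}
\label{shimura}
{\it Shimura varieties.}
Let $X$ be a connected Shimura variety, uniformized by a Hermitian
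symmetric domain through $q:D\to X$. A point or a subvariety of $X$ is
{\it Hodge generic} if it lies in no proper special subvariety of $X$.
There are countably many special subvarieties, so a very general point
of a Hodge generic subvariety is Hodge generic. An irreducible
analytic subset of $D$ is called {\it algebraic} if it is a component
of the intersection of $D$ with a closed algebraic subset of the
compact dual. We need two results.

\begin{enumerate}[{\bf (A)}]
\item\label{AS}
Let $S\subset X$ be a subvariety, let $Y\subset D$ be algebraic, and
let $Z$ be an irreducible component of $Y\cap q^{-1}(S)$. If
$$
\dim Z>\dim Y+\dim S-\dim X,
$$
then $q(Z)$ lies in a proper weakly special subvariety of $X$. This is
the Ax--Schanuel theorem of Mok, Pila and Tsimerman, \cite{MPT},
Thm.~1.1, applied to the product of $Y$ and the closure of $S$.
\item\label{WS}
If the adjoint group of $X$ is simple over $\Q$, then a weakly special
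subvariety containing a Hodge generic point is either that point or
all of $X$. This follows from the description of weakly special
subvarieties in \cite{Mo}, Thm.~4.3.
\end{enumerate}
Both apply to $X=\Ag$, with $D$ the Siegel upper half-space $\HH_g$.
\end{nota}

\begin{prop}
\label{factor}
Let $B$ be a principally polarized abelian variety of dimension $m$,
with $1\leq m\leq g$. Let $S\subset\Ag$ be a Hodge generic subvariety
such that
$$
\dim S\geq c:=mg-\frac{m(m-1)}{2}.
$$
Then some member of $S$ is isogenous to a product $B\times B'$.
\end{prop}

\begin{proof}
Let $\tau_B\in\HH_m$ be a period matrix for $B$, and put
$$
Y:=\Bigl\{\begin{pmatrix}\tau_B&0\\0&\tau'\end{pmatrix}:
\tau'\in\HH_{g-m}\Bigr\}\subset\HH_g.
$$
It is an algebraic submanifold of codimension $c$, and the zero set of
a holomorphic map $F:\HH_g\to\C^c$. Points of $\HH_g$ in the same
orbit of $\SP_{2g}(\Q)$ give isogenous abelian varieties. So it is
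enough to find $\sigma'\in\SP_{2g}(\Q)$ such that $\sigma'Y$ meets
$M:=q^{-1}(S)$.

Choose a smooth point $\tau$ of $M$ such that $q(\tau)$ is Hodge
generic. Since $\SP_{2g}(\R)$ acts transitively on $\HH_g$, there is
$\sigma\in\SP_{2g}(\R)$ with $\tau\in\sigma Y$. Let $Z$ be a component
of $M\cap\sigma Y$ through $\tau$. Suppose that $\dim Z>\dim S-c$.
Then $Z$ has positive dimension, and $q(Z)$ lies in a proper weakly
special subvariety by \ref{shimura}~(\ref{AS}). As $q(Z)$ contains
$q(\tau)$, this contradicts \ref{shimura}~(\ref{WS}).

So $M\cap\sigma Y$ has codimension $c$ in $M$ at $\tau$. Hence, in
suitable local coordinates on $M$, there is a closed ball
$\Delta\subset M$ of complex dimension $c$, centered at $\tau$, which
meets $\sigma Y$ only at $\tau$. In other words, $\tau$ is the only
zero of the holomorphic map
$$
F\circ\sigma^{-1}:\Delta\la\C^c.
$$
An isolated zero of such a map has positive multiplicity. By
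Rouch\'e's theorem in several variables, $F\circ\sigma'^{-1}$ has a
zero in $\Delta$ for every $\sigma'$ close enough to $\sigma$. Since
$\SP_{2g}(\Q)$ is dense in $\SP_{2g}(\R)$, we may take $\sigma'$
rational.
\end{proof}

We can now prove the bound announced in the introduction.

\begin{thm}
\label{main}
Let $g,h\geq 1$, and let $S\subset\Ag$ be a Hodge generic subvariety.
If every member of $S$ is a quotient of the Jacobian of a curve of
genus at most $h$, then
$$
\dim S<g\,(2\log_2h+4).
$$
\end{thm}

\begin{proof}
Let $m$ be the least integer such that $\frac38\cdot 2^{m/2}>h$. Then
\begin{equation}
\label{mbound}
1\leq m\leq 2\log_2(8h/3)+1<2\log_2h+4.
\end{equation}
So it suffices to show that $\dim S\leq mg$. This is clear if $m>g$,
because $\dim\Ag=g(g+1)/2$.

Suppose that $m\leq g$ and $\dim S>mg$. Let $B_m$ be as in
Theorem~\ref{example}. By Proposition~\ref{factor}, $B_m$ is a
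quotient of a member of $S$, and hence of a Jacobian of genus at most
$h$. Thus
$$
\tfrac38\cdot 2^{m/2}\leq\gamma(B_m)\leq h,
$$
contradicting the choice of $m$.
\end{proof}

\begin{cor}
\label{verygen}
Let $S\subset\Ag$ be a Hodge generic subvariety of dimension $d$. Then
every curve in a very general member of $S$ has genus greater than
$2^{d/(2g)-2}$.
\end{cor}

\begin{proof}
Let $h$ be an integer with $1\leq h\leq 2^{d/(2g)-2}$. Surjections from
Jacobians of genus at most $h$ onto members of $\Ag$ are parametrized
by countably many schemes of finite type. So $S\cap\Qgh$ is a
countable union of constructible sets. If one of them were dense in
$S$, it would contain a Hodge generic subvariety of dimension
$d\geq g(2\log_2h+4)$, against Theorem~\ref{main}.

Hence a very general member $A$ of $S$ is not in $\Qgh$. It is also
simple, being Hodge generic. So each curve $C\to A$ induces a
surjection $J(C)\to A$, and therefore $g(C)>h$.
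\end{proof}

\begin{remark}
\label{sharp}
For $h\geq g\geq 2$, the locus $\Qgh$ contains the Jacobian locus,
which is Hodge generic of dimension $3g-3$. So, if $g\leq h\leq g^a$,
the largest dimension of a Hodge generic subvariety of $\Qgh$ lies
between $3g-3$ and $g(2a\log_2g+4)$.

At the other extreme, the intersection of $g-1$ general members of
$|3\Theta|$ is a curve of genus $h=1+(g-1)3^gg!/2$. For this value of
$h$ we have $\Qgh=\Ag$, while Theorem~\ref{main} gives $O(g^2\log g)$.
So at both extremes the theorem is off by a factor of at most
$O(\log g)$. It improves on the bound $3h-3$ as soon as $h$ exceeds a
constant multiple of $g\log g$.
\end{remark}

\begin{cor}
\label{appl}
Let $S\subset\Ag$ be a Hodge generic subvariety.
\begin{enumerate}[{\rm (i)}]
\item\label{a1} If every member $(A,\Theta)$ of $S$ is generated by an
integral one-dimensional subscheme of $\Theta$-degree at most
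$\delta$, then
$$
\dim S<g\,(4\log_2\delta+9).
$$
In particular, if $S$ consists of Prym--Tyurin varieties of exponent
$e$, then $\dim S<g\,(4\log_2(eg)+9)$.
\item\label{a2} If every member of $S$ is isogenous to the Albanese
variety of a smooth projective variety of degree at most $\delta$ in
some projective space, then
$$
\dim S<g\,(4\log_2\delta+2).
$$
\item\label{a3} If every member of $S$ is isogenous to the Albanese
variety of a minimal surface of general type with $K^2\leq\kappa$,
then
$$
\dim S<g\,(2\log_2\kappa+11).
$$
\end{enumerate}
\end{cor}

\begin{proof}
An integral one-dimensional subscheme of degree $d$ in projective
space has geometric genus at most $d^2/2$, as one sees by projecting
to a plane. For (\ref{a1}), embed $A$ by $|3\Theta|$ and apply
Theorem~\ref{main} with $h\leq 9\delta^2/2$. A Prym--Tyurin variety of
exponent $e$ is generated by the image of its Abel--Prym map, which
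has $\Theta$-degree at most $eg$.

For (\ref{a2}), the Jacobian of a smooth linear curve section maps
onto the Albanese variety, by the Lefschetz theorem. So we may take
$h\leq\delta^2/2$.

For (\ref{a3}), the system $|4K|$ has no base points by \cite{Bo}, and
$H^1(-4K)=0$ because $K$ is nef and big. Hence a general member of
$|4K|$ is smooth and connected, and its Jacobian maps onto the
Albanese variety. Its genus is $10K^2+1\leq 11\kappa$.
\end{proof}

\begin{nota}
\label{pel}
{\it Families with extra endomorphisms.}
We finish with some families which are not Hodge generic in $\Ag$.

Let $E$ be a totally real or an imaginary quadratic number field. Let
$W$ be an $E$-vector space of dimension $2g$ over $\Q$, and $\psi$ a
symplectic form on the $\Q$-vector space $W$ such that
$\psi(av,v')=\psi(v,\bar av')$ for all $a\in E$. Let $\mathbf U$ be the
group of $E$-linear automorphisms of $(W,\psi)$. It is a connected
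algebraic group over $\Q$, so $\mathbf U(\Q)$ is dense in
$\mathbf U(\R)$.

Let $D$ be the space of $E$-linear complex structures on $W\otimes\R$
which are polarized by $\psi$. It is a Hermitian symmetric domain,
homogeneous under $\mathbf U(\R)$. Each point of $D$ defines an abelian
variety of dimension $g$ up to isogeny, and the isogeny class is
constant on the orbits of $\mathbf U(\Q)$. Let $X$ be the quotient of
$D$ by a neat congruence subgroup. If $\dim X>0$, it is a connected
Shimura variety whose adjoint group is simple over $\Q$.

Let $r$ be the largest dimension of a totally isotropic $E$-subspace
of $W$. There are two cases.
\begin{enumerate}[(a)]
\item\label{real} If $E$ is totally real, write $g=[E:\Q]\,n$. Then
$\dim D=g(n+1)/2$ and $r=n$.
\item\label{imag} If $E$ is imaginary quadratic, let $(p,p')$ be the
signature of the Hermitian form attached to $\psi$, so that $g=p+p'$.
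Then $\dim D=pp'$. An indefinite Hermitian form of rank at least $3$
over $E$ is isotropic, by Meyer's theorem applied to the underlying
rational quadratic form. Hence $r\geq\min(p,p')-1$.
\end{enumerate}
\end{nota}

\begin{thm}
\label{endo}
Let $X$ be as in \ref{pel}, and let $S$ be a subvariety which is Hodge
generic in $X$. Suppose that every member of $S$ is a quotient of the
Jacobian of a curve of genus at most $h$. Then
$$
\dim S<g\,(2\log_2h+4).
$$
If moreover $S$ is dense in $X$, then $h\geq\frac38\cdot 2^{r/2}$.
\end{thm}

\begin{proof}
We may assume $\dim X>0$. Let $1\leq m\leq r$, and let $B_m$ be as in
Theorem~\ref{example}. Endow
$$
W_0:=H_1(B_m,\Q)\otimes_\Q E
$$
with the tensor product of the Riemann form of $B_m$ and the positive
definite form $\operatorname{tr}_{E/\Q}(a\bar b)$. The complex
structure of $B_m$ induces on $W_0\otimes\R$ a polarized $E$-linear
complex structure $J_0$. The space $W_0$ has dimension $2m$ over $E$,
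and contains a totally isotropic $E$-subspace of dimension $m$. So it
is a sum of $m$ hyperbolic planes. Since $m\leq r$, there is an
orthogonal decomposition $W\cong W_0\oplus W'$ over $E$.

Let $D'$ be the domain attached to $W'$, and put
$Y:=\{J_0\}\times D'\subset D$. Then $Y$ is an algebraic submanifold,
and $B_m$ is an isogeny factor of each of its members. The codimension
$c$ of $Y$ is $[E:\Q]\,(mn-m(m-1)/2)$ in Case~(\ref{real}), and
$pp'-(p-m)(p'-m)$ in Case~(\ref{imag}). In both cases $c\leq mg$.

If $\dim S\geq c$, the proof of Proposition~\ref{factor} applies word
for word, with $\mathbf U$ in place of $\SP_{2g}$, and with $F$ a
system of $c$ local equations for $Y$ near $\sigma^{-1}\tau$. It shows
that $B_m$ is a quotient of a member of $S$. Therefore
\begin{equation}
\label{pelineq}
1\leq m\leq r\ \text{ and }\ \dim S\geq c
\quad\Longrightarrow\quad h\geq\tfrac38\cdot 2^{m/2}.
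\end{equation}
Taking $m=r$ gives the last statement of the theorem, which is trivial
if $r=0$.

For the first statement, let $m$ be the least integer with
$\frac38\cdot 2^{m/2}>h$. By \eqref{mbound}, it is enough to show that
$\dim S\leq mg$. If $m\leq r$, then \eqref{pelineq} gives
$\dim S<c\leq mg$. If $m>r$, then $n<m$ in Case~(\ref{real}), and
$\min(p,p')\leq m$ in Case~(\ref{imag}). Either way,
$\dim S\leq\dim D\leq mg$.
\end{proof}

\begin{thebibliography}{GMST}

\bibitem[A]{A} N. Alvarado,
{\it Seshadri constants and the degree of curves in abelian
varieties.} arXiv:2606.09418.

\bibitem[BPR]{BPR} M. Baker, S. Payne and J. Rabinoff,
{\it On the structure of non-Archimedean analytic curves.}
In: Tropical and non-Archimedean geometry, Contemp. Math. {\bf 605}
(2013), 93--121.

\bibitem[BCV]{BCV} F. Bardelli, C. Ciliberto and A. Verra,
{\it Curves of minimal genus on a general abelian variety.}
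Compositio Math. {\bf 96} (1995), 115--147.

\bibitem[BP]{BP} F. Bardelli and G. P. Pirola,
{\it Curves of genus $g$ lying on a $g$-dimensional Jacobian variety.}
Invent. Math. {\bf 95} (1989), 263--276.

\bibitem[Be]{Be} V. Berkovich,
{\it Spectral theory and analytic geometry over non-Archimedean
fields.} Math. Surveys Monogr. {\bf 33}, Amer. Math. Soc., 1990.

\bibitem[Bo]{Bo} E. Bombieri,
{\it Canonical models of surfaces of general type.}
Publ. Math. IH\'ES {\bf 42} (1973), 171--219.

\bibitem[BL]{BL} S. Bosch and W. L\"utkebohmert,
{\it Degenerating abelian varieties.}
Topology {\bf 30} (1991), 653--698.

\bibitem[CP]{CP} E. Colombo and G. P. Pirola,
{\it Some density results for curves with non simple Jacobians.}
Math. Ann. {\bf 288} (1990), 161--178.

\bibitem[D]{D} O. Debarre,
{\it Degrees of curves in abelian varieties.}
Bull. Soc. Math. France {\bf 122} (1994), 343--361.

\bibitem[ES]{ES} P. Engel and S. Schreieder,
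{\it On the degree of subvarieties on abelian varieties.}
arXiv:2606.31894.

\bibitem[EtS]{EtS} S. Eterovi\'c and T. Scanlon,
{\it Likely intersections.} arXiv:2211.10592.

\bibitem[FC]{FC} G. Faltings and C.-L. Chai,
{\it Degeneration of abelian varieties.}
Ergeb. Math. Grenzgeb. (3) {\bf 22}, Springer, 1990.

\bibitem[GMST]{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni and
J. Tsimerman,
{\it Compact subvarieties of the moduli space of complex abelian
varieties.} arXiv:2404.06009.

\bibitem[KU]{KU} N. Khelifa and D. Urbanik,
{\it Existence and density of typical Hodge loci.} arXiv:2303.16179.

\bibitem[Marc]{Marc} V. O. Marcucci,
{\it On the genus of curves in a Jacobian variety.} arXiv:1102.4314.

\bibitem[Mart]{Mart} O. Martin,
{\it On a conjecture of Voisin on the gonality of very general abelian
varieties.} Adv. Math. {\bf 369} (2020), 107173.

\bibitem[MPT]{MPT} N. Mok, J. Pila and J. Tsimerman,
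{\it Ax--Schanuel for Shimura varieties.}
Ann. of Math. (2) {\bf 189} (2019), 945--978.

\bibitem[Mo]{Mo} B. Moonen,
{\it Linearity properties of Shimura varieties, I.}
J. Algebraic Geom. {\bf 7} (1998), 539--567.

\bibitem[P89]{P89} G. P. Pirola,
{\it Curves on generic Kummer varieties.}
Duke Math. J. {\bf 59} (1989), 701--708.

\bibitem[P95]{P95} G. P. Pirola,
{\it Abel--Jacobi invariant and curves on generic abelian varieties.}
In: Abelian varieties (Egloffstein, 1993), de Gruyter, 1995.

\bibitem[T]{T} A. Thuillier,
{\it Th\'eorie du potentiel sur les courbes en g\'eom\'etrie
analytique non archim\'edienne. Applications \`a la th\'eorie
d'Arakelov.} Thesis, Universit\'e de Rennes 1, 2005.

\bibitem[V]{V} C. Voisin,
{\it Chow ring and gonality of general abelian varieties.}
Ann. H. Lebesgue {\bf 1} (2018), 313--332.

\bibitem[W]{W} G. Welters,
{\it Curves of twice the minimal class on principally polarized
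abelian varieties.} Indag. Math. {\bf 49} (1987), 87--109.

\end{thebibliography}

\end{document}
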